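\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\UU}{\mathbf{U}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
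\newcommand{\cX}{\mathcal{X}}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\al}{\alpha}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\les}{\lesssim}
\renewcommand{\div}{\operatorname{div}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}

\title[Vorticity blowup on prescribed sets]{Vorticity blowup on prescribed sets and at the self-similar rate in compressible Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be any nonempty compact subset of a smooth submanifold of codimension two in $\R^d$. We construct solutions of the isentropic compressible Euler equations, with smooth, localized, non-vacuous data, whose density and vorticity blow up exactly on $K$. In $\R^3$ the set $K$ may be a point, a Cantor set, or any smooth knot or link. No symmetry is imposed, and the limit of the rescaled vorticity on $K$ can be prescribed. For subsets of submanifolds of codimension three we obtain vorticity blowup for every adiabatic exponent $\gamma>1$. For $d\ge4$ and non-exceptional $\gamma<(15-4\sqrt2)/9$, we construct solutions with $\|\omega(t)\|_{L^\infty}\asymp(T-t)^{-1}$, so that the vorticity is not integrable in time.
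\end{abstract}

\maketitle

\section{Introduction}

We study the isentropic compressible Euler equations in $\R^d$, $d\ge2$,
\begin{equation}\label{euler0}
\pa_t(\rho\uu)+\div(\rho\uu\otimes\uu)+\na\big(\tfrac1\gamma\rho^\gamma\big)=0,\qquad \pa_t\rho+\div(\rho\uu)=0,
\end{equation}
with adiabatic exponent $\gamma>1$. Set $\al=\frac{\gamma-1}{2}$ and $\sigma=\frac1\al\rho^\al$. For smooth solutions with $\rho>0$, the system \eqref{euler0} becomes
\begin{equation}\label{euler}
\pa_t\uu+\uu\cdot\na\uu+\al\sigma\na\sigma=0,\qquad \pa_t\sigma+\uu\cdot\na\sigma+\al\sigma\div\uu=0.
\end{equation}
The vorticity is the antisymmetric matrix $\omega=\curl\uu$ with entries $\omega_{il}=\pa_iu_l-\pa_lu_i$. Our initial data will be smooth, bounded away from vacuum, and constant outside a compact set.

Such data can form shocks, and they can also implode. Smooth implosions were discovered by Merle--Rapha\"el--Rodnianski--Szeftel \cite{MRRS1,MRRS2}; their solutions are radial and carry no vorticity. Chen--Cialdea--Shkoller--Vicol \cite{CCSV} added a swirl to the planar implosion and obtained the first vorticity blowup, at one point of $\R^2$. Chen \cite{Chen} then used axisymmetry to place the planar implosion on a round sphere $S^{d-2}\subset\R^d$, and proved vorticity blowup for all $d\ge3$.

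These results have three restrictions. The singular set is dictated by the symmetry. The exponent $\gamma$ must avoid an exceptional set that is not explicit. Finally, the vorticity grows like $(T-t)^{-\beta}$ with $\beta<1$, so it is integrable in time and negligible compared with $\div\uu$. We remove the first restriction in all dimensions, the second for $d\ge3$, and the third for $d\ge4$ and $\gamma$ close to $1$.

\subsection{Implosion on a compact set}

Throughout the paper, $M\subset\R^d$ is a smooth embedded submanifold of codimension $k\ge2$, not necessarily closed, and $K\subset M$ is nonempty and compact. If $k=d$, then $K$ is a finite set. We write $N_zM$ for the normal space at $z\in M$ and $\Pi_z$ for the orthogonal projection onto it. A \emph{normal $2$-form} is a smooth field $\Omega$ of antisymmetric matrices on $M$ with $\Omega(z)=\Pi_z\Omega(z)\Pi_z$. We also fix an arbitrary neighborhood $\cU$ of $K$ in $\R^d$ and an arbitrary constant $\sigma_\infty>0$.

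Let $(\bar\UU,\bar\Sigma)$ be a radial self-similar profile in $\R^k$ with blowup speed $r$; see Section \ref{sec:profile}. Being radial, it is defined on each $N_zM$ without a choice of basis.

\begin{definition}\label{def:implode}
A solution $(\uu,\sigma)$ of \eqref{euler} \emph{implodes on $K$} at time $T$ with profile $(\bar\UU,\bar\Sigma)$ if the following hold.
\begin{itemize}
\item[(a)] It is $C^\infty$ on $(\R^d\times[0,T])\setminus(K\times\{T\})$ and $\inf\sigma>0$. It equals $(0,\sigma_\infty)$ outside a fixed compact subset of $\cU$.
\item[(b)] For all $z\in K$ and $y\in\R^d$,
\[
\lim_{t\to T^-}r(T-t)^{1-1/r}(\uu,\sigma)\big(z+(T-t)^{1/r}y,t\big)=(\bar\UU,\bar\Sigma)(\Pi_zy).
\]
\item[(c)] $\|\na(\uu,\sigma)(t)\|_{L^\infty}\le C(T-t)^{-1}$ for $0\le t<T$.
\end{itemize}
The \emph{vorticity blowup set} is the set of $x$ such that $\omega$ is unbounded in every neighborhood of $(x,T)$.
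\end{definition}

\subsection{The main results}

Let $\Gamma_2$ and $\Gamma_3$ be the countable sets of exponents excluded in \cite{MRRS1} in dimensions $2$ and $3$. In our main theorem, $\gamma$, $r$ and the profile are exactly those of \cite[Theorem 1]{Chen}.

\begin{theorem}[\bf Main result]\label{thm:main}
Let $d\ge2$ and $\gamma\notin\Gamma_2$. Let $(\bar\UU,\bar\Sigma)$ be a planar profile with speed $r$ from Theorem \ref{thm:profiles}(i), and set $\beta=\frac{r-1}{r\al}\in(0,1)$. Suppose that $M$ has codimension $2$. For every normal $2$-form $\Omega$ there exist $T>0$ and a solution of \eqref{euler} which implodes on $K$ with this profile and satisfies
\begin{equation}\label{eq:limit}
\lim_{t\to T^-}(T-t)^\beta\omega(z,t)=\Omega(z)\ \ \text{uniformly for }z\in K,\qquad \|\omega(t)\|_{L^\infty}\le C(T-t)^{-\beta}.
\end{equation}
In particular, there is such a solution whose vorticity blowup set is exactly $K$.
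\end{theorem}

The next two theorems use three-dimensional profiles. They involve the threshold
\[
\gamma_*=\tfrac19\big(15-4\sqrt2\big)\approx1.038 .
\]

\begin{theorem}[\bf All adiabatic exponents]\label{thm:allgamma}
Let $d\ge3$ and $\gamma>1$, and suppose that $M$ has codimension $3$. There is a solution of \eqref{euler} which implodes on $K$ with the profile of Theorem \ref{thm:profiles}(ii) and has vorticity blowup set $K$. It satisfies $\|\omega(t)\|_{L^\infty}\asymp(T-t)^{-\beta}$ as $t\to T^-$, for some $\beta\in(0,1)$. If $\gamma\ge\gamma_*$, then $\beta=\frac{2(r-1)}{3r\al}$, and \eqref{eq:limit} can be achieved for every normal $2$-form $\Omega$.
\end{theorem}

\begin{theorem}[\bf The self-similar rate]\label{thm:critical}
Let $d\ge4$ and $\gamma\in(1,\gamma_*)\setminus\Gamma_3$. Suppose that $M$ has codimension $3$ and that $K$ has empty interior in $M$; for example, $K$ may be a point. There is a solution of \eqref{euler} which implodes on $K$ with a profile of Theorem \ref{thm:profiles}(iii), has vorticity blowup set $K$, and satisfies
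\begin{equation}\label{eq:critical}
\frac{c}{T-t}\le\|\omega(t)\|_{L^\infty}\le\frac{C}{T-t}
\end{equation}
for some $c,C>0$ and all $t$ close to $T$. In particular, $\int_0^T\|\omega(t)\|_{L^\infty}\,dt=\infty$.
\end{theorem}

\begin{remark}[\bf Examples]
If $M$ is orientable and $k=2$, we may take for $\Omega$ the area form of the normal planes. The vorticity then blows up at the exact rate $(T-t)^{-\beta}$ at every point of $K$. The choice $K=M=S^{d-2}$ gives the profile, the rate and the localization in \cite[Theorem 1]{Chen}, with a limit in place of the two-sided bound. In $\R^3$ we may instead take any smooth knot or link, an arc, or one point. Subsets of $\R^{d-2}\times\{0\}$ give blowup sets of every Hausdorff dimension in $[0,d-2]$.
\end{remark}

\begin{remark}[\bf What is not proved]
The data in \cite{Chen} come from a finite co-dimension stability theorem in the axisymmetric class. We prove no stability statement. We also do not know whether \eqref{eq:critical} is possible for $d=2,3$.
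\end{remark}

\subsection{Related results on singularity formation}

\subsubsection{Shock formation}
Sideris \cite{Si} proved finite-time breakdown in three dimensions. Detailed descriptions of the first shock are given in \cite{ChMi} for irrotational flows, and in \cite{LuSp,BSV} for flows with vorticity. In the latter works the vorticity stays bounded.

\subsubsection{Smooth implosions}
Buckmaster--Cao-Labora--G\'omez-Serrano \cite{BCG} constructed smooth profiles in $\R^3$ for all $\gamma>1$. Cao-Labora--G\'omez-Serrano--Shi--Staffilani \cite{CGSS} proved finite co-dimension stability under non-radial perturbations. As explained in \cite{CCSV}, that result does not decide whether the vorticity blows up. More recently, Chen--Shkoller--Vicol \cite{CSV} found smooth non-isentropic implosions and studied their stability. Cicortas--Rodnianski--Sandine \cite{CRS} showed that small perturbations of self-similar implosions can form an earlier shock.

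\subsubsection{Other related singularities}
For incompressible Euler, every singularity has non-integrable vorticity \cite{BKM}. Blowup from smooth data in that setting is the subject of the recent preprints \cite{OAI,ABC}. To our knowledge, Theorem \ref{thm:critical} gives the first smooth non-vacuous data for \eqref{euler0} that lead to non-integrable vorticity. For semilinear wave equations, blowup on a prescribed compact set was obtained by Killip--Visan \cite{KV} and Cazenave--Martel--Zhao \cite{CMZ}.

\vspace{0.1in}
\noindent\textbf{Organization of the paper.}
Section \ref{sec:setup} introduces the profiles and explains the strategy. Section \ref{sec:lin} solves the linearized equations. Section \ref{sec:approx} builds an approximate solution near $M$. Section \ref{sec:exact} corrects it to an exact solution and proves Theorems \ref{thm:main}--\ref{thm:critical}. Appendix \ref{app:ode} contains an ODE lemma.

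\section{Self-similar setup and ideas of the proof}\label{sec:setup}

We write $v=(\uu,\sigma)$ and use the remaining time $\theta=T-t$ as a variable; $T$ will be chosen last. Then \eqref{euler} reads $\cP(v)=0$, where
\begin{equation}\label{eq:P}
\cP(v)=-\pa_\theta v+Q(v,v),\qquad Q(v,v')=\big(\uu\cdot\na\uu'+\al\sigma\na\sigma',\ \uu\cdot\na\sigma'+\al\sigma\div\uu'\big).
\end{equation}
We have $Q(v,v')=\sum_iA_i(v)\pa_iv'$ with symmetric matrices $A_i(v)$ that are linear in $v$. For a unit vector $n$ they satisfy $|\sum_in_iA_i(v)|\le(1+\al)|v|$.

\subsection{Self-similar profiles}\label{sec:profile}
For $y\in\R^k$ let $\xi=|y|$. A \emph{regular profile} with speed $r\in(1,2)$ is a smooth radial solution $\bar\UU=\bar U(\xi)\frac y\xi$, $\bar\Sigma=\bar\Sigma(\xi)>0$ on $\R^k$ of
\begin{equation}\label{eq:profile}
(r-1)\bar V+y\cdot\na\bar V+Q(\bar V,\bar V)=0,\qquad\bar V=(\bar\UU,\bar\Sigma),
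\end{equation}
with the following two properties:
\begin{gather}
|\na^i\bar V(y)|\les_i(1+\xi)^{1-r-i}\quad\text{for all }i\ge0,\label{eq:decay}\\
\xi+\bar U-\al\bar\Sigma\ \text{ has exactly one zero }\xi_s>0,\text{ and this zero is simple.}\label{eq:sonic}
\end{gather}
Condition \eqref{eq:sonic} says that the profile crosses the sonic line once, transversally. The following known results are our only input from the theory of implosions.

\begin{theorem}[\bf Existence of profiles \cite{MRRS1,BCG}]\label{thm:profiles}
Set $r_*=1+\frac{2\al}{(1+\sqrt\al)^2}$ if $\gamma<\frac53$, and $r_*=\frac{1+3\al}{1+\sqrt3\al}$ if $\gamma\ge\frac53$.
\begin{itemize}
\item[(i)] For $\gamma\notin\Gamma_2$ there is a sequence of speeds $r$, each with $\frac{r-1}{r\al}<1$, which admit a regular profile in $\R^2$.
\item[(ii)] For every $\gamma>1$ there is a regular profile in $\R^3$ with speed $r\in(1,r_*)$.
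\item[(iii)] For $\gamma\in(1,\frac53)\setminus\Gamma_3$ there are regular profiles in $\R^3$ with speeds $r_n\to r_*$.
\end{itemize}
\end{theorem}

Parts (i) and (iii) come from \cite[Theorem 1.2]{MRRS1}. There the exceptional sets are shown to be countable by analyticity and a numerical non-vanishing check. Part (ii) is \cite[Theorem 1.1]{BCG}.

For (i), the bound on $r$ and \eqref{eq:decay} are recorded in \cite[Lemma 2.1]{Chen}. That lemma also gives $1+\bar U'-\al|\bar\Sigma'|>0$ on $[0,\xi_s]$ and $\xi+\bar U-\al\bar\Sigma>0$ on $(\xi_s,\infty)$, where $\xi_s$ is the sonic point. These imply \eqref{eq:sonic}. For (ii) and (iii), positivity, \eqref{eq:decay}, and the inequality $1+\bar U'-\al|\bar\Sigma'|>0$ on $[0,\infty)$ are recorded in \cite[Section 1.3]{CGSS}, and \eqref{eq:sonic} follows again.

From now on we fix a regular profile in $\R^k$ and set
\[
\kappa=\frac{r-1}{k\al},\qquad\bar F=\xi+\bar U,\qquad\bar C=\al\bar\Sigma .
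\]

\subsection{Homogeneous functions}
Let $\HH=([0,\infty)\times\R^k)\setminus\{(0,0)\}$, with points $(\tau,\zeta)$. A function on $\HH$ is \emph{homogeneous of degree $\mu$} if $f(b^r\tau,b\zeta)=b^\mu f(\tau,\zeta)$ for all $b>0$. Define $R>0$ by $\tau^2R^{-2r}+|\zeta|^2R^{-2}=1$. Then $R$ is smooth on $\HH$, radial in $\zeta$, and homogeneous of degree $1$. Moreover,
\[
\max(\tau^{1/r},|\zeta|)\le R\les\tau^{1/r}+|\zeta|,\qquad R(\tau,0)=\tau^{1/r}.
\]

For $\mu\in\R$, let $\cH_\mu$ be the space of finite sums $\sum_if_i(\log R)^i$, where each $f_i\in C^\infty(\HH)$ is homogeneous of degree $\mu$ and contains only finitely many spherical harmonics in $\zeta$. Equivalently, a smooth $f$ lies in $\cH_\mu$ if a power of $r\tau\pa_\tau+\zeta\cdot\na_\zeta-\mu$ annihilates it and its rotations span a finite-dimensional space. We have $\cH_\mu\cH_{\mu'}\subset\cH_{\mu+\mu'}$. The derivatives $\pa_\tau$ and $\na_\zeta$ lower the degree by $r$ and $1$. A vector belongs to a function class if its components do.

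The self-similar solution is
\[
\bar v=(\bar\uu,\bar\sigma)=\tfrac1r\tau^{1/r-1}\bar V(\zeta/\tau^{1/r}).
\]
It solves $\pa_\tau\bar v=Q(\bar v,\bar v)$ in $\R^k$. We write $\bar c=\al\bar\sigma$, $\bar\rho=\bar c^{1/\al}$ and $D=-\pa_\tau+\bar\uu\cdot\na_\zeta$.

\begin{lemma}[\bf Lagrangian labels]\label{lem:label}
The function $\bar v$ extends smoothly to $\HH$, with $\bar\sigma>0$. We have $0<\kappa<1$ and $\bar F/\xi>0$. There is a positive radial function $h\in C^\infty(\HH)$, homogeneous of degree $-\kappa$, such that $a=h\zeta$ satisfies $Da=0$ and $\det\na_\zeta a=\bar\rho$. The map $(\tau,\zeta)\mapsto(\tau,a)$ is a diffeomorphism of $\HH$.
\end{lemma}

\begin{proof}
By \eqref{eq:decay}, $|\na_\zeta^i\bar v|\les R^{1-r-i}$. The equation then bounds all derivatives of $\bar v$ near each point $(0,\zeta)\in\HH$, which gives the extension. Since $D\log\bar\sigma=-\al\div\bar\uu$ is bounded near that point, $\bar\sigma(0,\zeta)>0$.

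The last equation in \eqref{eq:profile} is
\[
\big(\xi^{k-1}\bar\Sigma^{1/\al}\bar F\big)'=k(1-\kappa)\,\xi^{k-1}\bar\Sigma^{1/\al}.
\]
Integrating from $0$, we see that $\bar F/\xi$ has the sign of $1-\kappa$ on $[0,\infty)$. This sign is positive because $\bar F/\xi\to1$ at infinity. Define $h$ by
\[
h^k=\frac{\bar\rho}{1-\kappa}\cdot\frac{\bar F}{\xi}=\frac{\bar\rho}{1-\kappa}\Big(1+\frac{r\tau\,\bar\uu\cdot\zeta}{|\zeta|^2}\Big).
\]
The two expressions show that $h$ is smooth and positive on $\HH$. The integrated identity says that
\[
|a|^k=k\int_0^{|\zeta|}\bar\rho(\tau,s)s^{k-1}ds.
\]
Conservation of mass and radial symmetry give $Da=0$. The same formula gives $\det\na_\zeta a=\bar\rho$. It also shows that $|\zeta|\mapsto|a|$ is increasing, and this map is onto because $|a|\asymp|\zeta|R^{-\kappa}$.
\end{proof}

\subsection{Linearization around the profile}
Regard $\bar v$ as a solution in $\R^k\times\R^{d-k}$ that is independent of the last variables. On perturbations $w=(\uu^\perp,\uu^\parallel,\sigma)(\tau,\zeta)$, the linearized operator $\cL w=-\pa_\tau w+Q(\bar v,w)+Q(w,\bar v)$ has components
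\begin{equation}\label{eq:L}
\begin{aligned}
\cL_\perp w&=D\uu^\perp+\uu^\perp\cdot\na\bar\uu+\na(\bar c\sigma),\qquad\cL_\parallel w=D\uu^\parallel,\\
\cL_\sigma w&=\bar c\,\big[D(\sigma/\bar c)+\bar\rho^{-1}\div(\bar\rho\,\uu^\perp)\big].
\end{aligned}
\end{equation}
In the last line we used $D\bar c=-\al\bar c\div\bar\uu$ and $\na\bar\rho/\bar\rho=\na\bar\sigma/\bar c$. The operator $\cL$ maps $\cH_\mu$ to $\cH_{\mu-r}$. Since $\na\bar\uu$ is symmetric, any scalar functions $b,\psi$ satisfy
\begin{equation}\label{eq:lie}
D(b\na\psi)+(b\na\psi)\cdot\na\bar\uu=(Db)\na\psi+b\na(D\psi).
\end{equation}

\subsection{Ideas of the proof}
Without symmetry, each unstable mode of the profile can be multiplied by an arbitrary function on $M$. When $\dim M\ge1$, one therefore cannot expect finite co-dimension stability. We prescribe the solution at the singularity instead.

\vspace{0.05in}
\noindent\textbf{(a) Linear solvability.} The map $\cL:\cH_\mu\to\cH_{\mu-r}$ is onto for every $\mu$. Eigenvalues only produce powers of $\log R$, so we do not need to locate them.

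\vspace{0.05in}
\noindent\textbf{(b) Expansion near $M$.} On the normal space at $z$ we place the profile with blowup time $T+\vp(z)$, where $\vp\ge0$ vanishes exactly on $K$. We choose $\vp$ so that its derivatives are almost as small as $\vp$ itself. Curvature terms and tangential derivatives then gain almost a full power of $R$, and (a) removes them to all orders.

\vspace{0.05in}
\noindent\textbf{(c) Rotating modes.} The kernel of $\cL$ contains explicit rotating modes. Adding one that decays relative to the profile gives Theorems \ref{thm:main} and \ref{thm:allgamma}. For $k=3$, $\gamma<\gamma_*$ and $r$ near $r_*$, the lowest mode grows. We multiply it by a power of $\vp(z)$, chosen so that on each fiber with $\vp(z)>0$ it reaches a small fixed fraction of the profile at time $T$. This amplitude is smooth, and it produces the rate \eqref{eq:critical}.

\vspace{0.05in}
\noindent\textbf{(d) Exact solutions.} The error that is small because the growing mode is small is removed by solving forward in time. The remaining error vanishes to infinite order at $t=T$ and is removed by solving backward in time.

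\subsection{Comparison with existing works}
Treating the curvature of $M$ as a lower order perturbation of a planar implosion is the idea of \cite{Chen}. For $k=2$, our lowest rotating mode is a particular solution of the linearized swirl equation of \cite{CCSV}. Unlike those papers, we use no coercivity or semigroup estimates.

Several other tools are borrowed. Expansions with logarithms at a prescribed blowup surface go back to Kichenassamy--Littman \cite{KL}. A blowup time that depends on the point is used in \cite{KV,CMZ}, where the leading order is an ODE blowup. The backward compactness argument follows Merle \cite{Me} and \cite{CMZ}. The splitting of the linearized flow into a transported part and a potential part is Goldstein's \cite{Go}. Following an unstable mode by a high order expansion is Grenier's method \cite{Gr}.

\subsection{Notation}
We write $A\les B$ if $A\le CB$, and $A\asymp B$ if $A\les B\les A$. Constants may depend on the fixed data and on the indices in the estimate. We fix a smooth function $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

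\section{Linear analysis}\label{sec:lin}

In this section all functions are defined on $\HH$, and $\na=\na_\zeta$.

\subsection{The transport equation}

\begin{lemma}\label{lem:transport}
For every $\mu\in\R$, the map $D:\cH_\mu\to\cH_{\mu-r}$ is onto.
\end{lemma}

\begin{proof}
We use the coordinates $(\tau,a)$. In them $D=-\pa_\tau$, the scaling field is $Z=r\tau\pa_\tau+(1-\kappa)a\cdot\na_a$, and rotations act on $a$ in the usual way. Let $f\in\cH_{\mu-r}$, and fix an integer $N\ge1$ with $(1-\kappa)N>\mu$.

A Taylor coefficient of $f$ of order $i$ at $a=0$ equals $\tau^{-1+(\mu-(1-\kappa)i)/r}$ times a polynomial in $\log\tau$. It has a primitive equal to $\tau^{(\mu-(1-\kappa)i)/r}$ times a polynomial in $\log\tau$. Using these primitives, form a polynomial $G$ in $a$ such that $-\pa_\tau G$ is the Taylor polynomial of $f$ of degree $N-1$. Then
\[
g_0=\chi\big(|a|\tau^{-(1-\kappa)/r}\big)G\in\cH_\mu,
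\]
and $f_1=f-Dg_0\in\cH_{\mu-r}$ vanishes to order $N$ at $a=0$.

By scaling, for bounded $a$ and $\tau\to\infty$, every derivative of $f_1$ is $O\big(\tau^{-1+(\mu-(1-\kappa)N)/r}(\log\tau)^C\big)$. Hence $g_1=\int_\tau^\infty f_1(\tau',a)\,d\tau'$ is smooth on $\HH$, and $Dg_1=f_1$. This integral commutes with rotations, and
\[
(Z-\mu)^ng_1=\int_\tau^\infty(Z-\mu+r)^nf_1\,d\tau'=0
\]
for large $n$. Thus $g_0+g_1\in\cH_\mu$ solves the equation.
\end{proof}

\subsection{The acoustic wave equation}
Define
\[
\Box\psi=-D(\bar c^{-2}D\psi)+\bar\rho^{-1}\div(\bar\rho\na\psi).
\]

\begin{lemma}\label{lem:wave}
For every $\mu\in\R$, the map $\Box:\cH_\mu\to\cH_{\mu-2}$ is onto.
\end{lemma}

\begin{proof}
By linearity we may take a right side $f(\log R)^i$, where $f$ is homogeneous of degree $\mu-2$ and is a radial function times a homogeneous harmonic polynomial $Y$ of degree $n$. We will find $\psi_\lambda\in C^\infty(\HH)$, homogeneous of degree $\lambda$ and meromorphic in $\lambda\in\mathbb C$, such that
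\begin{equation}\label{eq:family}
\Box\psi_\lambda=R^{\lambda-\mu}f .
\end{equation}

\emph{Step 1. Reduction to an ODE.} For $\tau>0$ put $y=\zeta/\tau^{1/r}$ and $\psi_\lambda=\tau^{\lambda/r}Y(y)p(\xi)$. With $\cT=\bar F\pa_\xi+n\bar F/\xi$, equation \eqref{eq:family} becomes
\[
p''+\frac{k+2n-1}{\xi}p'+\frac{\bar\Sigma'}{\al\bar\Sigma}\Big(p'+\frac n\xi p\Big)-(\cT-\lambda-r+2)\big[\bar C^{-2}(\cT-\lambda)p\big]=g_\lambda .
\]
The function $g_\lambda$ is smooth and even in $\xi$, and entire in $\lambda$. Expanding, we obtain
\begin{equation}\label{eq:ode}
\Big(1-\frac{\bar F^2}{\bar C^2}\Big)p''+\Big(\frac{k+2n-1}{\xi}+b_1+\frac{2\lambda\bar F}{\bar C^2}\Big)p'+\Big(-\frac{\lambda^2}{\bar C^2}+\lambda b_2+b_3\Big)p=g_\lambda .
\end{equation}
Here $b_1$ is smooth and odd, $b_2$ and $b_3$ are smooth and even, and none of them depends on $\lambda$. By \eqref{eq:sonic} and $\bar F\ge0$, the only singular points in $[0,\infty)$ are $0$ and $\xi_s$.

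Lemma \ref{lem:frob} applies at both points. At $0$, the coefficient $A(0,\lambda)$ in that lemma is $k+2n-1>0$, and the smooth solutions are even by uniqueness. At $\xi_s$, it is a nonconstant affine function of $\lambda$. We obtain a particular solution $\tilde p_0$ and a homogeneous solution $p_0$ on $[0,\xi_s)$, with $p_0(0)=1$. We also obtain a particular solution $\tilde p_1$ and a homogeneous solution $p_1$ on $(0,\infty)$, with $p_1(\xi_s)=1$. All four are smooth in $\xi$ and meromorphic in $\lambda$.

\emph{Step 2. Matching.} We claim that the Wronskian of $p_0$ and $p_1$ does not vanish identically in $\lambda$. Take $\lambda$ real, very negative, and not a pole. In \eqref{eq:ode}, the coefficient of $p$ is then negative on $[0,\xi_s]$, and the coefficient of $p'$ is negative at $\xi_s$. The coefficient of $p''$ is positive on $[0,\xi_s)$.

If the Wronskian vanished, $p_0$ would extend to a real smooth homogeneous solution on $[0,\xi_s]$, with a positive maximum. At an interior maximum, $p_0'=0$ and $p_0''\le0$. At a maximum at $0$, the derivative terms add up to $(k+2n)p_0''(0)\le0$. At a maximum at $\xi_s$, we have $p_0'\ge0$ and the second order term vanishes. In each case the left side of \eqref{eq:ode} is negative, which is a contradiction.

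Therefore $\tilde p_0-\tilde p_1=c_0p_0+c_1p_1$ on $(0,\xi_s)$, with $c_0,c_1$ meromorphic in $\lambda$. The function $p=\tilde p_0-c_0p_0=\tilde p_1+c_1p_1$ is a smooth even solution on $[0,\infty)$. It defines $\psi_\lambda$ for $\tau>0$.

\emph{Step 3. Smoothness at $\tau=0$.} For $\zeta\ne0$ write $\psi_\lambda=|\zeta|^{\lambda-n}Y(\zeta)\hat p(s)$ with $s=\tau|\zeta|^{-r}$. On $|\zeta|=1$, equation \eqref{eq:family} is a linear second order ODE for $\hat p$. By Lemma \ref{lem:label}, its coefficients and right side are smooth up to $s=0$, and they are entire in $\lambda$. The coefficient of $\hat p''$ at $s=0$ is $-\bar c(0,\zeta)^{-2}\ne0$. Hence $\psi_\lambda$ extends smoothly to $\HH$ and remains meromorphic in $\lambda$.

\emph{Step 4. Taking a residue.} Set
\[
\psi=i!\operatorname*{Res}_{\lambda=\mu}\,(\lambda-\mu)^{-i-1}\psi_\lambda.
\]
By \eqref{eq:family}, $\Box\psi=f(\log R)^i$. The function $R^{\mu-\lambda}\psi_\lambda$ is homogeneous of degree $\mu$ and has at most a pole at $\lambda=\mu$. Expanding $R^{\lambda-\mu}$ in powers of $\lambda-\mu$ shows that $\operatorname{Re}\psi\in\cH_\mu$. This is the required solution.
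\end{proof}

\subsection{The linearized system}

\begin{proposition}\label{prop:onto}
Let $\mu\in\R$.
\begin{itemize}
\item[(a)] The map $\cL:\cH_\mu\to\cH_{\mu-r}$ is onto.
\item[(b)] The map $\cL_{\rm pot}(\psi,\sigma)=\big(D\psi+\bar c\sigma,\ \cL_\sigma(\na\psi,0,\sigma)\big)$ is onto from $\cH_{\mu+1}\times\cH_\mu$ to $\cH_{\mu+1-r}\times\cH_{\mu-r}$.
\end{itemize}
\end{proposition}

\begin{proof}
(a) Let $(f^\perp,f^\parallel,g)\in\cH_{\mu-r}$. Lemma \ref{lem:transport} gives $\uu^\parallel$. Since $\det\na a=\bar\rho$, Cramer's rule gives $f^\perp=\sum_if_i\na a_i$ with $f_i\in\cH_{\mu-r+\kappa}$. Solve $Db_i=f_i$ and put $\mathbf b=\sum_ib_i\na a_i\in\cH_\mu$. By Lemma \ref{lem:wave}, there is $\psi\in\cH_{\mu+1}$ with
\[
\Box\psi=g/\bar c-\bar\rho^{-1}\div(\bar\rho\,\mathbf b).
\]
By \eqref{eq:L} and \eqref{eq:lie}, the choice $\uu^\perp=\mathbf b+\na\psi$, $\sigma=-D\psi/\bar c$ solves the system.

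(b) Given a right side $(f,g)$, solve $\Box\psi=g/\bar c-D(f/\bar c^2)$ and put $\sigma=(f-D\psi)/\bar c$.
\end{proof}

\subsection{Rotating modes}
For an integer $j\ge0$, a \emph{rotation field of order $j$} is a homogeneous polynomial vector field $X$ on $\R^k$ of degree $j+1$ with $\zeta\cdot X=0$ and $\div X=0$. For $j=0$ these are the antisymmetric linear maps. For $k=3$, the field $\zeta_3^j(-\zeta_2,\zeta_1,0)$ is an example of order $j$. Define
\begin{equation}\label{eq:beta}
\beta_j=\frac{(j+2)\kappa-j}{r}.
\end{equation}

\begin{lemma}\label{lem:mode}
Let $X$ be a rotation field of order $j$. Then $\hat w_1=(h^{j+2}X,0,0)$ is homogeneous of degree $1-r\beta_j$, and $\cL\hat w_1=0$. If $X\ne0$, then $\curl(h^{j+2}X)$ does not vanish identically on $\{\tau=1\}$. If $\Omega$ is antisymmetric and $X_l=\frac12h(1,0)^{-2}\sum_i\Omega_{il}\zeta_i$, then
\begin{equation}\label{eq:mode0}
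\curl(h^2X)(\tau,0)=\tau^{-\beta_0}\Omega .
\end{equation}
\end{lemma}

\begin{proof}
Since $\zeta\cdot X=0$, we have $h^{j+2}X=\sum_iX_i(a)\na a_i$. Thus $\cL_\perp\hat w_1=0$ by \eqref{eq:lie}. Any radial multiple of $X$ is divergence free, so $\cL_\sigma\hat w_1=0$.

The first identity also shows that $\curl(h^{j+2}X)$ is the pullback of the $2$-form $\curl X$ by the diffeomorphism $a$. If it vanishes, then $X$ is the gradient of $\zeta\cdot X/(j+2)=0$. Finally, \eqref{eq:mode0} follows from $h(\tau,0)=\tau^{-\kappa/r}h(1,0)$.
\end{proof}

\section{Construction of the approximate solution}\label{sec:approx}

Fix $j\ge0$ with $\beta_j\neq1$. Fix a rotation field $X_z$ of order $j$ on each $N_zM$, depending smoothly on $z\in M$. Set
\[
q=r|1-\beta_j|>0,\qquad\nu=\min(1,q).
\]
In the \emph{decaying case} $\beta_j<1$, the mode $\hat w_1$ has degree $1-r+q$, and we put $\delta=0$. In the \emph{growing case} $\beta_j>1$, it has degree $1-r-q$, and $\delta\in(0,1]$ is a parameter. All bounds in this section are uniform in $\delta$.

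\subsection{Coordinates and function classes}
Let $d_K$ be a regularized distance to $K$ \cite[Chapter VI]{St}. Thus $d_K\asymp\operatorname{dist}(\cdot,K)$, and $|\na^ld_K|\les d_K^{1-l}$ off $K$. Let $M'$ be a relatively compact open neighborhood of $K$ in $M$ on which $d_K\le1$. Let $\cO\subset\cU$ be a thin tubular neighborhood of $M'$. In a local orthonormal normal frame $e_1,\dots,e_k$, a point $x\in\cO$ is written uniquely as $x=z+\sum_i\zeta_ie_i(z)$ with $z\in M'$. We regard functions of $z$ as functions on $\cO$. Define
\begin{equation}\label{eq:weights}
\vp(z)=e^{-1/d_K(z)},\quad\tau=\theta+\vp(z),\quad R=R(\tau,\zeta),\quad\ell=\delta\vp^{1/r},\quad\eta=R+\frac\ell R,
\end{equation}
with $\vp=0$ on $K$. We work on $\cD=([0,\theta_0]\times\cO)\setminus(\{0\}\times K)$, with $\theta_0$ and $\cO$ so small that $R\le1$. Then $\ell\le\delta R$ and $R\le\eta\le R+\delta$.

Where $\vp>0$ we have $|\na^l\log\vp|\les|\log\vp|^{l+1}$. Hence every positive power of $\vp$ is smooth. For $0<\e<1$, $0<b'<b$ and $i\ge0$ we also have
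\begin{equation}\label{eq:flat}
|\na^l\vp|\les\vp^{1-\e},\qquad\big|\na^l\big(\ell^b(\log\ell)^i\big)\big|\les\ell^{b'} ,
\end{equation}
where $\ell^b(\log\ell)^i$ is extended by zero to $\{\ell=0\}$.

Split $\na=\na^\perp+\na^\parallel$, with $\na^\perp=\Pi_z\na=\sum_ie_i\pa_{\zeta_i}$. Correspondingly $Q=Q_0+Q_1$, and we set $\cP_0(v)=-\pa_\theta v+Q_0(v,v)$. The operators $\cP_0$ and $\cL$ act on each normal fiber separately. The function $\bar v(\tau,\zeta)$, with velocity $\sum_i\bar u_ie_i$, does not depend on the frame. It solves $\cP_0(\bar v)=0$.

\begin{definition}
Let $m\in\R$ and $N\ge0$. The class $\cS^{m,N}$ consists of the smooth functions $f$ on $\cD$ such that
\[
|\pa_\theta^i\na^lf|\les R^{m-ri-l}\eta^N\quad\text{for all }i,l\ge0 .
\]
A function belongs to $\cA^{m,N}$ if, over each of finitely many frame charts covering $\overline{M'}$, it is a finite sum of terms
\begin{equation}\label{eq:term}
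c(z)g(x)f(\tau,\zeta),\qquad f\in\cH_\mu,\qquad|\na^lc|\les R^{m-\mu-\e}\eta^N\ \text{ for all }l\ge0,\ \e>0 .
\end{equation}
Here $\mu$ may vary from term to term, $c$ is smooth, and $g$ is smooth with bounded derivatives. Only $c$ may depend on $\delta$. We write $\cS^{m,\infty}=\bigcap_N\cS^{m,N}$ and $\cS^\infty=\bigcap_m\cS^{m,0}$.
\end{definition}

A change of frame replaces $f(\tau,\zeta)$ by $f(\tau,O(z)\zeta)$ with $O(z)$ orthogonal. Since $f$ contains finitely many spherical harmonics, this is a finite sum of smooth functions of $z$ times elements of $\cH_\mu$. Thus $\cA^{m,N}$ does not depend on the frames.

\begin{lemma}\label{lem:class}
Let $\cX$ stand for either $\cA$ or $\cS$.
\begin{itemize}
\item[(a)] The class $\cX^{m,N}$ decreases in $m$ and $N$. We have $\cX^{m,N}\cX^{m',N'}\subset\cX^{m+m',N+N'}$, and $\cX^{m+b,N}\subset\cX^{m,N+b}$ for $b\ge0$. The derivatives $\pa_\theta$ and $\na$ lower $m$ by $r$ and $1$.
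\item[(b)] The derivative $\na^\parallel$ preserves $\cA^{m,N}$. Moreover, $\cA^{m,N}\subset\cS^{m-\e,N}$ for every $\e>0$.
\item[(c)] We have $\bar v\in\cA^{1-r,0}\cap\cS^{1-r,0}$, $R^b\in\cS^{b,0}$ for $b\in\R$, $\ell\in\cS^{1,1}$, and $\eta\in\cS^{0,1}$.
\item[(d)] For $E\in\cA^{m-r,N}$ there is $w\in\cA^{m,N}$ with $\cL w-E\in\cA^{m-r+1,N}$. Likewise, $\cL_{\rm pot}$ maps $\cA^{m+1,N}\times\cA^{m,N}$ onto $\cA^{m+1-r,N}\times\cA^{m-r,N}$ modulo $\cA^{m+2-r,N}\times\cA^{m+1-r,N}$.
\end{itemize}
\end{lemma}

\begin{proof}
The inclusions in (a) follow from $R\le1$ and $R\le\eta\le2$. The action of $\pa_\theta$ and $\na^\perp$ on \eqref{eq:term} is clear. For the tangential derivative,
\[
\na^\parallel\big[f(\tau,\zeta)\big]=(\na^\parallel\vp)\,\pa_\tau f+\sum_i(\na^\parallel\zeta_i)\,\pa_{\zeta_i}f .
\]
By \eqref{eq:flat} and $\vp\le R^r$, all derivatives of $\vp$ are $O(R^{r-\e})$. This compensates the loss from $\pa_\tau$. Since $\zeta_i=0$ on $M$, the function $\na^\parallel\zeta_i$ vanishes on $M$. It is therefore a sum of terms $\zeta_lg_l(x)$, which compensates the loss from $\pa_{\zeta_i}$. This proves (a) and the first claim of (b). Every element of $\cA^{m,N}$ is $O(R^{m-\e}\eta^N)$, and applying this to its derivatives gives the second claim.

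By \eqref{eq:flat}, $\tau\in\cS^{r,0}$. The chain rule then shows that a smooth homogeneous function of $(\tau,\zeta)$ of degree $b$ satisfies the bounds of $\cS^{b,0}$. Next, $\ell\le R\eta$, and for $l\ge1$ we have $|\na^l\ell|\les\ell^{1/2}\le(R\eta)^{1/2}\le\eta$. This gives (c).

For (d), a partition of unity in $z$ reduces the problem to one chart. Expand the velocity in normal and tangent frames. In each term \eqref{eq:term} write $g(x)=g(z)+\sum_i\zeta_ig_i(x)$. The second part gains one in the first index. To the first part apply Proposition \ref{prop:onto}, using that $\cL$ and $\cL_{\rm pot}$ commute with multiplication by functions of $z$.
\end{proof}

\subsection{An irrotational background}
We first remove the geometric errors without creating vorticity.

\begin{lemma}\label{lem:irrot}
There is $v_0=(\na\psi,\sigma)$ with $v_0-\bar v\in\cA^{2-r,0}$ and $\cP(v_0)\in\cA^{2-2r+q,0}$.
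\end{lemma}

\begin{proof}
We have $\cP(\na\psi,\sigma)=(\na\cB,\cG)$, where
\[
\cB=-\pa_\theta\psi+\tfrac12|\na\psi|^2+\tfrac\al2\sigma^2,\qquad\cG=-\pa_\theta\sigma+\na\psi\cdot\na\sigma+\al\sigma\Delta\psi .
\]
Put $\bar B=\frac12(|\bar\uu|^2+\al\bar\sigma^2)$ and $\bar\psi=(\zeta\cdot\bar\uu+r\tau\bar B)/(2-r)\in\cH_{2-r}$. Homogeneity and $\pa_\tau\bar\uu=\na_\zeta\bar B$ give $\na_\zeta\bar\psi=\bar\uu$ and $\pa_\tau\bar\psi=\bar B$. We show that for each $n\ge1$ there are $\psi\in\bar\psi+\cA^{3-r,0}$ and $\sigma\in\bar\sigma+\cA^{2-r,0}$ with
\[
\cB\in\cA^{2-2r+n,0},\qquad\cG\in\cA^{1-2r+n,0}.
\]
For $n=1$ take $(\bar\psi,\bar\sigma)$. Every term left in $\cB$ and $\cG$ contains $\na^\parallel$, so Lemma \ref{lem:class}(b) applies.

Given the claim for $n$, use Lemma \ref{lem:class}(d) to choose $(\psi',\sigma')\in\cA^{2-r+n,0}\times\cA^{1-r+n,0}$ with $\cL_{\rm pot}(\psi',\sigma')=-(\cB,\cG)$ modulo the next classes. Add this pair to $(\psi,\sigma)$. Apart from $\cL_{\rm pot}(\psi',\sigma')$, each new term contains $\na^\parallel$, or contains $\psi-\bar\psi$ or $\sigma-\bar\sigma$, or is quadratic in $(\psi',\sigma')$. Each of these gains at least one in the first index, which proves the claim for $n+1$. Taking $n\ge q+1$ completes the proof.
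\end{proof}

\subsection{The expansion on each fiber}

\begin{lemma}\label{lem:fiber}
Put $\mathfrak a=1$ in the decaying case and $\mathfrak a=\ell^q$ in the growing case. There are functions $w_n$, $n\ge1$, with $w_1=\mathfrak a\hat w_1$, such that
\begin{equation}\label{eq:fiber}
\cL w_n=-\sum_{i=1}^{n-1}Q_0(w_i,w_{n-i}).
\end{equation}
They satisfy $w_n\in\cA^{1-r,nq}$, and $w_n\in\cS^{1-r,N}$ for every $N<nq$.
\end{lemma}

\begin{proof}
Start from $\hat w_1$, defined on each fiber by $X_z$. Proposition \ref{prop:onto}(a) and a partition of unity in $z$ give exact solutions $\hat w_n$ of \eqref{eq:fiber}, independent of $\delta$. Locally they are finite sums of terms $c(z)f(\tau,\zeta)$, with $c$ smooth and $f\in\cH_{1-r\pm nq}$. The sign is $+$ in the decaying case. There we take $w_n=\hat w_n\in\cA^{1-r+nq,0}$ and apply Lemma \ref{lem:class}.

In the growing case we rescale each fiber. Set
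\[
w_n(z,\tau,\zeta)=\ell^{1-r}\hat w_n(z,\tau/\ell^r,\zeta/\ell)\quad\text{if }\ell(z)>0,
\]
and $w_n=0$ if $\ell(z)=0$. This scaling fixes $\bar v$, so it preserves \eqref{eq:fiber}, and $w_1=\ell^q\hat w_1$. Put $G=\log(R/\ell)\ge0$. Locally, $w_n$ is a finite sum of terms
\begin{equation}\label{eq:rescaled}
c(z)f(\tau,\zeta)\,e^{-nqG}G^i,
\end{equation}
where $f\in\cH_{1-r}$ is homogeneous.

Expanding $G=\log R-\log\ell$ writes \eqref{eq:rescaled} in the form \eqref{eq:term} with $\mu=1-r-nq$. By \eqref{eq:flat}, the coefficients and their derivatives are $O(\ell^{nq-\e})$. Since $\ell\le R\eta$ and $R\eta\ge R^2$, this is $O(R^{nq-2\e}\eta^{nq})$. Thus $w_n\in\cA^{1-r,nq}$.

For the last claim we must not lose a power of $R$. We have
\[
|\log\vp|\les|\log\ell|\le|\log R|+G\les R^{-1/2}(1+G).
\]
Hence $|\pa_\theta^i\na^lG|\les R^{-ri-l}(1+G)^{l+1}$. Since $e^{-G}\le\eta$, the factor $e^{-nqG}G^i$ lies in $\cS^{0,N}$ for every $N<nq$. The claim follows from \eqref{eq:rescaled}.
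\end{proof}

\subsection{Summation and localization}
Write $v_\infty=(0,\sigma_\infty)$.

\begin{proposition}\label{prop:approx}
After shrinking $\cO$ and $\theta_0$, the following holds for all small $\delta$. There is $v_{\rm ap}\in\cS^{1-r,0}$, equal to $v_\infty$ outside a fixed compact subset of $\cO$, such that
\begin{equation}\label{eq:approx}
v_{\rm ap}-v_0-w_1\in\cS^{1-r,q+\nu/2},\qquad\sigma_{\rm ap}\gtrsim R^{1-r},
\end{equation}
and $\cP(v_{\rm ap})\in\cS^{1-2r,\infty}$.
\end{proposition}

\begin{proof}
\emph{Step 1. Finite order.} For $W\in\cA^{1-r,q}$ and $v^\sharp\in\cA^{2-r,0}$, put $v=\bar v+W+v^\sharp$ and
\[
\cE=\cP(v)-\cP_0(\bar v+W)=\cL v^\sharp+Q_0(W,v^\sharp)+Q_0(v^\sharp,W)+Q_0(v^\sharp,v^\sharp)+Q_1(v,v).
\]
Lemma \ref{lem:class} gives two rules for $N\ge q$.
\begin{itemize}
\item Adding an element of $\cA^{1-r,N}$ to $W$ changes $\cE$ by an element of $\cA^{2-2r,N}$.
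\item Adding $v'\in\cA^{2-r,N}$ to $v^\sharp$ changes $\cE$ by $\cL v'$ plus an element of $\cA^{2-2r,N+\nu}$.
\end{itemize}
Let $W_n=w_1+\dots+w_n$. We construct $v^{(n)}=\bar v+W_n+v_n^\sharp$ whose error $\cE_n$ lies in $\cA^{2-2r,q+(n-1)\nu}$. For $n=1$ take $v^{(1)}=v_0+w_1$, and use Lemma \ref{lem:irrot} and the first rule. Given $v^{(n)}$, Lemma \ref{lem:class}(d) provides $v_n'\in\cA^{2-r,q+(n-1)\nu}$ with $\cL v_n'+\cE_n\in\cA^{2-2r,q+n\nu}$. Since $(n+1)q\ge q+n\nu$, the two rules show that we may take $v^{(n+1)}=v^{(n)}+w_{n+1}+v_n'$.

Set $N_n=q+(n-\frac12)\nu$. Lemmas \ref{lem:class} and \ref{lem:fiber} give $v^{(n)}\in\cS^{1-r,0}$ and
\[
f_n:=v^{(n+1)}-v^{(n)}\in\cS^{1-r,N_n}.
\]
By \eqref{eq:fiber}, $\cP_0(\bar v+W_n)$ is a sum of terms $Q_0(w_i,w_l)$ with $i+l>n$, so it lies in $\cS^{1-2r,nq}$. Therefore $\cP(v^{(n)})\in\cS^{1-2r,n\nu}$.

\emph{Step 2. Summation.} Since $\eta\in\cS^{0,1}$, the functions $\chi(\eta/\e)$ are bounded in $\cS^{0,0}$ uniformly in $\e$. Choose $\e_n\downarrow0$, independently of $\delta$, so that the seminorms of $\chi(\eta/\e_n)f_n$ in $\cS^{1-r,N_{n-1}}$ with at most $n$ derivatives are below $2^{-n}$. The sum
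\[
v^*=v^{(1)}+\sum_{n\ge1}\chi(\eta/\e_n)f_n
\]
is locally finite on $\cD$. Each $(1-\chi(\eta/\e_n))f_n$ lies in $\cS^{1-r,\infty}$, so $v^*-v^{(n)}\in\cS^{1-r,N_n}$ for every $n$. It follows that $\cP(v^*)\in\cS^{1-2r,\infty}$.

\emph{Step 3. Localization.} We have $v^*-\bar v\in\cS^{1-r,\nu/2}$, $\bar\sigma\asymp R^{1-r}$, and $\eta\le R+\delta$. Thus $\sigma^*\ge\frac12\bar\sigma$ once $\cO$, $\theta_0$ and $\delta$ are small. Take $\chi_0\in C_c^\infty(\cO;[0,1])$ equal to $1$ near $K$, and put $v_{\rm ap}=\chi_0v^*+(1-\chi_0)v_\infty$. Where $\chi_0\ne1$ we have $R\gtrsim1$. Hence $v_{\rm ap}-v^*\in\cS^\infty$, and all the claims follow.
\end{proof}

\section{Exact solutions and vorticity blowup}\label{sec:exact}

We keep the notation of Section \ref{sec:approx}, and write $\curl^\perp$ for the curl on the normal fibers.

\begin{theorem}[\bf Exact solutions]\label{thm:exact}
Fix a regular profile in $\R^k$, an integer $j\ge0$ with $\beta_j\ne1$, and a smooth family $X_z$ of rotation fields of order $j$. There are $T>0$ and, in the growing case, $\delta>0$, for which the following holds. Some solution of \eqref{euler} implodes on $K$ at time $T$ with this profile, is constant outside $\cO$, and satisfies on $\cO$
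\begin{equation}\label{eq:vort}
\big|\omega-\mathfrak a\curl^\perp(h^{j+2}X_z)\big|\les R^{-r}\eta^{q+\nu/2}.
\end{equation}
\end{theorem}

We first deduce the main results. Theorem \ref{thm:exact} is then proved in Sections \ref{sec:forward}--\ref{sec:backward}.

\subsection{Proofs of Theorems \ref{thm:main}--\ref{thm:critical}}
A vector bundle of positive rank over $M$ has a smooth section that is nonzero on a dense subset of $K$. Indeed, take a countable dense subset of $K$. The sections that are nonzero at a given point form an open dense set in the $C^\infty$ topology, and Baire's theorem applies. We call such a section \emph{generic}. Note also that the vorticity blowup set is closed, and that it is contained in $K$ by Definition \ref{def:implode}(a).

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $k=2$ and $j=0$, so that $\beta_0=\beta<1$. Define $X_z$ from $\Omega(z)$ as in Lemma \ref{lem:mode}. We are in the decaying case, where $\eta=R$ and $q=r-r\beta$. The right side of \eqref{eq:vort} is $R^{-r\beta+\nu/2}$, and the main term is homogeneous of degree $-r\beta$. Hence $|\omega|\les R^{-r\beta}\le\theta^{-\beta}$. At $z\in K$ we have $R^r=\tau=\theta$, and \eqref{eq:mode0} gives
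\[
|\theta^\beta\omega(z,t)-\Omega(z)|\les\theta^{\nu/(2r)}.
\]
This proves \eqref{eq:limit}. For generic $\Omega$, the vorticity blowup set is $K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:allgamma}]
Take $k=3$. We have $\beta_0>0$ and $\beta_j-\beta_{j+1}=(1-\kappa)/r\in(0,1)$. Thus the least $j$ with $\beta_j<1$ satisfies $\beta:=\beta_j\in(0,1)$. Apply Theorem \ref{thm:exact} with this $j$ and a generic family $X_z$. As above, $|\omega|\les\theta^{-\beta}$. For $z\in K$ and $y\in N_zM$, estimate \eqref{eq:vort} gives
\[
\lim_{\theta\to0}\theta^\beta\omega(z+\theta^{1/r}y,T-\theta)=\curl^\perp(h^{j+2}X_z)(1,y).
\]
By Lemma \ref{lem:mode}, this is nonzero for some $y$ whenever $X_z\ne0$. This proves the lower bound and identifies the blowup set.

The quantity $\beta_0=\frac{2(r-1)}{3r\al}$ increases with $r$. At $r=r_*$ it equals
\begin{equation}\label{eq:threshold}
\frac{4}{3(1+2\sqrt\al+3\al)}\quad\text{if }\gamma<\tfrac53,\qquad\frac{2(3-\sqrt3)}{3(1+3\al)}\quad\text{if }\gamma\ge\tfrac53 .
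\end{equation}
The second number is less than $1$. The first exceeds $1$ exactly when $\sqrt\al<(\sqrt2-1)/3$, that is, when $\gamma<\gamma_*$. Hence $j=0$ for $\gamma\ge\gamma_*$, and the proof of Theorem \ref{thm:main} gives \eqref{eq:limit}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:critical}]
By \eqref{eq:threshold} and Theorem \ref{thm:profiles}(iii), there is a regular profile in $\R^3$ with $\beta_0>1$. Apply Theorem \ref{thm:exact} with $j=0$ and a generic normal $2$-form $\Omega$. We are in the growing case, and $r\beta_0=r+q$. The upper bound in \eqref{eq:critical} follows from Definition \ref{def:implode}(c).

At a point $z\in M'$ we have $R^r=\theta+\vp(z)$. By \eqref{eq:mode0} and \eqref{eq:vort},
\begin{equation}\label{eq:lower}
R^r|\omega(z,t)|\ge(\ell/R)^q|\Omega(z)|-C(R+\ell/R)^{q+\nu/2}.
\end{equation}
Let $z_*\in K$ with $\Omega(z_*)\ne0$. Let $B$ be a small connected neighborhood of $z_*$ in $M'$ on which $|\Omega|\ge c_0>0$. Since $K$ has empty interior in $M$, the set $\vp(B)$ contains an interval $[0,\vp_1]$ with $\vp_1>0$.

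Fix $b\in(0,1)$. For every small $\theta$ there is $z\in B$ with $\vp(z)=b\theta$. At this point $R^r=(1+b)\theta$, and $\ell/R$ equals the constant $\delta_b=\delta(\frac b{1+b})^{1/r}$. Choose $b$ so small that $C(2\delta_b)^{q+\nu/2}\le\frac12c_0\delta_b^q$. Once $\theta$ is small enough that $R\le\delta_b$, estimate \eqref{eq:lower} gives
\[
|\omega(z,t)|\ge\frac{c_0\delta_b^q}{4\theta}.
\]
This proves \eqref{eq:critical}. Since $B$ can be arbitrarily small, $z_*$ lies in the vorticity blowup set. Such points are dense in $K$.
\end{proof}

\subsection{The forward correction}\label{sec:forward}
We use local existence and the $C^1$ continuation criterion for symmetric hyperbolic systems \cite[Chapter 2]{Ma}. Each correction $w$ of a background $v$ will solve an equation of the form
\begin{equation}\label{eq:diff}
\pa_\theta w=Q(v+w,w)+Q(w,v)+f,
\end{equation}
which is equivalent to $\cP(v+w)=\cP(v)-f$. The right side equals $Q(v,w)+Q(w,v+w)+f$, so we may view \eqref{eq:diff} as a linear system whose principal part depends only on $v$. A smooth solution with zero data therefore spreads from $\supp f$ with speed at most $(1+\al)\|v(\theta)\|_{L^\infty}$. For our backgrounds this speed is $O(\theta^{1/r-1})$, which is integrable. We extend $v_{\rm ap}$ by $v_\infty$ outside $\cO$.

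\begin{proposition}\label{prop:forward}
If $\delta$ is small, there is $v_1\in v_{\rm ap}+\cS^{1-r,\infty}$, equal to $v_\infty$ outside a compact subset of $\cO$, with $\sigma_1\gtrsim R^{1-r}$ and $\cP(v_1)\in\cS^\infty$.
\end{proposition}

\begin{proof}
In the decaying case $\eta=R$, and we take $v_1=v_{\rm ap}$. Consider the growing case. All constants below are independent of $\delta$.

\emph{Step 1. Splitting the error.} Write $\cP(v_{\rm ap})=E_1+E_2$ with $E_1=\chi(\ell/R^2)\cP(v_{\rm ap})$. Where $R^2\le\ell\le2R^2$ we have $\eta\asymp R$, so $\chi(\ell/R^2)\in\cS^{0,0}$ by Lemma \ref{lem:class}(c). Thus $E_1,E_2\in\cS^{1-2r,\infty}$. On $\supp E_1$ we have $\eta\le3R$, and therefore $E_1\in\cS^\infty$. On $\supp E_2$ we have
\begin{equation}\label{eq:E2}
R^2\le\ell,\qquad R\le\delta,\qquad\eta\le2\ell/R .
\end{equation}

Let $w=0$ for $\theta\ge\delta^r$. For decreasing $\theta$, let $w$ be the maximal smooth solution of \eqref{eq:diff} with $v=v_{\rm ap}$ and $f=E_2$. By finite propagation speed, $w$ is supported in the $C\delta$-neighborhood $\cO_\delta$ of $K\cup\{x:R(0,x)\le\delta\}$. These sets shrink to $K$ as $\delta\to0$. Since $\vp^{1/r}$ and $|\zeta|$ are Lipschitz, both are $O(\delta)$ on $\cO_\delta$.

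\emph{Step 2. Local self-similar variables.} Let $\Lambda\ge1$ be a constant to be fixed; $\delta$ will be small in terms of $\Lambda$. Fix $x_0\in\cO_\delta$, and mark the values of $\vp,\ell,\zeta$ at $x_0$ by the subscript $0$. For $0<\theta\le\delta^r$ define $L=L(\theta)$ by
\[
L^r=\theta+\vp_0+\Big(\frac{|\zeta_0|}{4\Lambda}\Big)^r .
\]
Then $L\les\delta$, $\ell_0/L\le\delta$, and $L\les R(\theta,x_0)\les\Lambda L$. We claim that on the ball $|x-x_0|\le\Lambda L$,
\begin{equation}\label{eq:ball}
R\gtrsim L\ \text{ everywhere},\qquad\eta\les\ell_0/L\ \text{ on }\supp E_2,
\end{equation}
with constants independent of $\Lambda$.

Since $\vp^{1/(4r)}$ is Lipschitz, on this ball we have
\[
\vp_0\les\vp+(\Lambda L)^{4r},\qquad\ell\les\ell_0+(\Lambda L)^4 .
\]
If $\theta+\vp_0\ge\frac12L^r$, the first inequality gives $\tau\gtrsim L^r$ for small $\delta$. Otherwise $|\zeta_0|\ge2\Lambda L$, and so $|\zeta|\ge L$. In both cases $R\gtrsim L$. On $\supp E_2$, \eqref{eq:E2} now gives $L^2\les\ell\les\ell_0+(\Lambda L)^4$. For small $\delta$ this forces $L^2\les\ell_0$, and then $\ell\les\ell_0$. Together with \eqref{eq:E2}, this proves \eqref{eq:ball}.

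Set $s=-\log L$, $y=(x-x_0)/L$, and $(V,\tilde V)=rL^{r-1}(v_{\rm ap},w)$. Equation \eqref{eq:diff} becomes
\begin{equation}\label{eq:ss}
\pa_s\tilde V+(r-1)\tilde V+y\cdot\na\tilde V+Q(V+\tilde V,\tilde V)+Q(\tilde V,V)=\mathcal F,\qquad\mathcal F=-r^2L^{2r-1}E_2 .
\end{equation}
By \eqref{eq:ball}, on $B_\Lambda=\{y\in\R^d:|y|\le\Lambda\}$ we have, for all $l$ and $N$,
\[
|\na_y^lV|\les1,\qquad|\na_y^l\mathcal F|\les(\ell_0e^s)^N .
\]
In particular $|V|\le C_0$ with $C_0$ independent of $\Lambda$. We fix $\Lambda=(1+\al)(C_0+1)$.

\emph{Step 3. Energy estimates.} Make the bootstrap assumption $\|\tilde V\|_{C^1(B_\Lambda)}\le1$. The boundary matrix $\Lambda I+\sum_in_iA_i(V+\tilde V)$ is then nonnegative on $\pa B_\Lambda$. Thus the boundary terms in the $H^m(B_\Lambda)$ energy identity for \eqref{eq:ss} have a favorable sign. The Moser commutator inequality on $B_\Lambda$ gives, for every $m$ and $N$,
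\[
\frac d{ds}\|\tilde V\|_{H^m(B_\Lambda)}\le C_m\|\tilde V\|_{H^m(B_\Lambda)}+C_{m,N}(\ell_0e^s)^N .
\]
The constant $C_m$ does not depend on $N$. Since $\tilde V$ vanishes initially, for $N>C_m$ we obtain
\begin{equation}\label{eq:local}
\|\tilde V(s)\|_{H^m(B_\Lambda)}\les(\ell_0e^s)^N\le\delta^N .
\end{equation}
Fix one $m>\frac d2+1$ and one such $N$. For small $\delta$, Sobolev embedding closes the bootstrap, uniformly in $x_0$. Hence $w$ is bounded in $C^1$ as long as $\theta$ stays away from $0$, and so it exists for all $\theta>0$. With this $\delta$, estimate \eqref{eq:local} holds for every $m$ and $N$.

Evaluating at $y=0$ and using $L\asymp R(\theta,x_0)$, we find
\[
|\na^lw|\les R^{1-r-l}(\ell/R)^N\quad\text{for all }l,N.
\]
Equation \eqref{eq:diff} then bounds the $\theta$-derivatives inductively. So $w$ extends smoothly to $\cD$, with $w\in\cS^{1-r,\infty}$ and $|w|\les\delta R^{1-r}$. For small $\delta$, the function $v_1=v_{\rm ap}+w$ satisfies $\sigma_1\gtrsim R^{1-r}$ and $\cP(v_1)=E_1$.
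\end{proof}

\subsection{The correction at the blowup time}
From now on $\delta$ is fixed. The error $\cP(v_1)$ vanishes to infinite order on $\{0\}\times K$. We make it vanish to infinite order on all of $\{\theta=0\}$.

\begin{lemma}\label{lem:flat}
There is $v_2\in v_1+\cS^\infty$, equal to $v_\infty$ outside a compact subset of $\cO$, such that $|v_2-v_1|\les\theta$ and $\|\cP(v_2)(\theta)\|_{H^m(\R^d)}\les\theta^N$ for all $m,N$.
\end{lemma}

\begin{proof}
Put $R_0(x)=R(0,x)$ for $x\in\cO\setminus K$. Insert a formal series $w=\sum_{n\ge1}\theta^ng_n(x)$ into \eqref{eq:diff}, with $v=v_1$ and $f=\cP(v_1)$. This determines the $g_n$ recursively, with supports in one compact subset of $\cO$. At $\theta=0$, each derivative of $v_1$ is bounded by a power of $R_0^{-1}$, while each derivative of $f$ is $O(R_0^N)$ for all $N$. By induction, $|\na^lg_n|\les R_0^N$ for all $l$ and $N$.

Choose $\e_n\downarrow0$ so that all derivatives of $\chi(\theta/\e_n)\theta^ng_n$ of order less than $n$ are bounded by $2^{-n}R_0^n$. Put
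\[
v_2=v_1+\sum_{n\ge1}\chi(\theta/\e_n)\theta^ng_n,
\]
with $g_n=0$ on $K$. This extension of $g_n$ is smooth because $R_0\les\operatorname{dist}(\cdot,K)$. Since $R_0\le R$, we have $v_2-v_1\in\cS^\infty$ and $\cP(v_2)\in\cS^\infty$. In particular these two functions have bounded derivatives of all orders. For $x\notin K$, the first vanishes at $\theta=0$, and the second vanishes there to infinite order. Taylor's formula gives the stated bounds for $x\notin K$, and continuity extends them to $K$.
\end{proof}

\subsection{The backward construction and proof of Theorem \ref{thm:exact}}\label{sec:backward}

\begin{proof}[Proof of Theorem \ref{thm:exact}]
\emph{Step 1. Uniform estimates.} Since $v_2\in\cS^{1-r,0}$ and $R\ge\theta^{1/r}$, we have
\begin{equation}\label{eq:bg}
\|\na^lv_2\|_{L^\infty}\les\theta^{-(r-1+l)/r}\le\theta^{-l},\qquad l\ge1 .
\end{equation}
For large $n$, let $w=w^{(n)}$ solve \eqref{eq:diff} for $\theta\ge1/n$, with $v=v_2$, $f=\cP(v_2)$, and zero data at $\theta=1/n$. Then $\cP(v_2+w)=0$. Define
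\[
e_m(\theta)^2=\sum_{l\le m}\theta^{2l}\|\na^lw(\theta)\|_{L^2}^2 .
\]

Apply $\na^l$ to \eqref{eq:diff} and pair with $\theta^{2l}\na^lw$. By symmetry of the matrices $A_i$, the top order term is bounded by $C(\theta^{-1}+\|\na w\|_{L^\infty})e_m^2$. The other terms involving $v_2$ come from products $\na^iv_2\,\na^{l+1-i}w$ with $1\le i\le l+1$. By \eqref{eq:bg},
\[
\theta^l\|\na^iv_2\,\na^{l+1-i}w\|_{L^2}\les\theta^{-1}e_m .
\]
The commutator that is quadratic in $w$ has $L^2$ norm at most $C\|\na w\|_{L^\infty}\|\na^lw\|_{L^2}$. Hence, as long as $\|w\|_{C^1}\le1$, Lemma \ref{lem:flat} gives
\[
\theta\frac d{d\theta}e_m\le C_me_m+C_{m,N}\theta^N .
\]
The constants are independent of $n$, and $C_m$ is independent of $N$. Integrating from $\theta=1/n$ with $N>C_m$, we get $e_m\les\theta^N$. Thus
\begin{equation}\label{eq:back}
\|w^{(n)}(\theta)\|_{H^m}\les\theta^N\quad\text{for all }m,N,\text{ uniformly in }n .
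\end{equation}
Take one $m>\frac d2+1$. By Sobolev embedding, there is $T\in(0,\theta_0]$, independent of $n$, for which the bootstrap closes on $[1/n,T]$. So $w^{(n)}$ exists on this interval and satisfies all the bounds \eqref{eq:back} there.

\emph{Step 2. Passing to the limit.} By finite propagation speed, after decreasing $T$, all $w^{(n)}$ are supported in one compact subset of $\cO$. The equation gives the bounds \eqref{eq:back} for all $\theta$-derivatives as well. By the Arzel\`a--Ascoli theorem, a subsequence converges in $C^\infty_{\rm loc}((0,T]\times\R^d)$. Every derivative of the limit $w$ is $O(\theta^N)$ for all $N$, so $w\in\cS^\infty$. With $t=T-\theta$, the function $v=v_2+w$ solves \eqref{euler} on $[0,T)$. By \eqref{eq:approx}, Proposition \ref{prop:forward} and Lemma \ref{lem:flat},
\begin{equation}\label{eq:final}
v-v_0-w_1\in\cS^{1-r,q+\nu/2},\qquad v-\bar v\in\cS^{1-r,\nu/2},\qquad|v-v_1|\les\theta .
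\end{equation}

\emph{Step 3. Properties of the solution.} The solution is smooth on $\cD\cap\{\theta\le T\}$ and equals $v_\infty$ outside a compact subset of $\cO$. Since $\sigma_1\gtrsim1$, the last bound in \eqref{eq:final} gives $\inf\sigma>0$ after a final decrease of $T$. This proves part (a) of Definition \ref{def:implode}. Part (c) follows from $|\na v|\les R^{-r}\le\theta^{-1}$.

For (b), let $x=z+\theta^{1/r}y$ with $z\in K$. The base point of $x$ is within $O(\theta^{1/r})$ of $z$, so $\vp$ and $\ell$ are $O(\theta^N)$ there for every $N$. The normal component of $x$ is $\theta^{1/r}\Pi_zy+O(\theta^{2/r})$. Hence $\tau/\theta\to1$, $R\asymp\theta^{1/r}$, and $\eta\to0$. The second bound in \eqref{eq:final} now gives (b).

Finally, the velocity of $v_0$ is a gradient, and the velocity of $w_1$ is $\mathfrak a h^{j+2}X_z$. By Lemmas \ref{lem:class} and \ref{lem:fiber}, $\na^\parallel w_1\in\cA^{1-r,q}\subset\cS^{-r,q+1/2}$. Taking the curl in the first bound of \eqref{eq:final} proves \eqref{eq:vort}.
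\end{proof}

\appendix

\section{A singular ODE with a parameter}\label{app:ode}

We need the classical Frobenius method for coefficients that are smooth but not necessarily analytic.

\begin{lemma}\label{lem:frob}
Let $I$ be a compact interval with $0$ in its interior. Let $A,B,g$ be entire functions of $\lambda$ with values in $C^\infty(I)$. Suppose that for each integer $i\ge0$ the function $i+A(0,\lambda)$ is not identically zero. Fix a constant $c$. Whenever $-A(0,\lambda)\notin\{0,1,2,\dots\}$, the problem
\[
xp''+Ap'+Bp=g,\qquad p(0)=c,
\]
has a unique solution in $C^\infty(I)$. This solution is meromorphic in $\lambda\in\mathbb C$.
\end{lemma}

\begin{proof}
Restrict $\lambda$ to a bounded open set. The coefficient of $x^i$ in the equation determines $(i+1)(i+A(0,\lambda))$ times the Taylor coefficient of $p$ of order $i+1$, in terms of the lower ones. So there is a unique polynomial $p_N$ of degree at most $N$, meromorphic in $\lambda$, with $p_N(0)=c$ and
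\[
g_N:=g-xp_N''-Ap_N'-Bp_N=O(|x|^N).
\]
We look for $u=(p-p_N)'$ in the space of continuous functions with finite norm $\sup|x|^{-N}|u|$. The equation becomes
\[
u(x)=\int_0^x\Big(g_N-Au-B\int_0^{x'}u\Big)\frac{dx'}{x'} .
\]
The linear part of the right side has operator norm at most $C/N$, with $C$ independent of $N$ and $\lambda$. For large $N$, a Neumann series gives a unique solution. It becomes holomorphic in $\lambda$ after multiplication by $\prod_{i<N}(i+A(0,\lambda))$. Only a bounded number of these factors can vanish on our set of $\lambda$.

The function $u$ is smooth for $x\ne0$. Differentiating the equation gives $u^{(l)}=O(|x|^{N-l})$ for $l\le N$, locally uniformly in $\lambda$ away from the poles. Thus $p\in C^N(I)$, with meromorphic dependence on $\lambda$. By uniqueness of the fixed point, $p$ does not depend on $N$, and so it is smooth. Any smooth solution has Taylor polynomial $p_N$ and solves the same integral equation, which proves uniqueness.
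\end{proof}

\end{document}
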